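\documentclass[11pt,onecolumn,twoside]{IEEEtran}

\usepackage{amsmath, amssymb, cite}

\newtheorem{thm}{Theorem}
\newtheorem{defin}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Fr}{\operatorname{Fr}}

\begin{document}
\title{The Computing Capacity of Noisy Gates Is Positive}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Information can be transmitted over noisy channels, and stored in noisy hardware, at constant
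redundancy.  Whether it can also be processed at constant redundancy is a question that goes
back to Elias (1958) and Taylor (1968).  This paper answers it affirmatively.  Below an absolute
noise threshold, any Boolean circuit of size $S$ and depth $D$ can be evaluated on $k$ inputs
by $O(kS)$ noisy gates in depth $O(D)$, with error probability $O(S)e^{-\Omega(k)}$.  Data are
held in a systematic code of constant rate that does not depend on the circuit.  The same
construction simulates a single cellular automaton or hypercube computer with constant overhead
in both hardware and time.  The main step is an asymptotically good code on which one
constant-depth circuit computes NAND, corrects errors, and returns its result in the same code.
The code comes from Hilbert modular surfaces in positive characteristic.  As an application,
von Neumann's logarithmic overhead is shown to be additive rather than multiplicative whenever
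logarithmically many inputs are processed together.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A coding theorem says that reliability has a bounded price.  Shannon's theorem spends a constant
number of channel uses per transmitted bit \cite{Shannon1948}.  Taylor's theorem spends a constant
number of components per stored bit, although the circuit that corrects errors is itself noisy
\cite{Taylor1968a,Kuznetsov1973}.  No such theorem has been available for general computation.
Von Neumann's method replaces each gate of a circuit of size $S$ by about $\log S$ noisy gates
\cite{VonNeumann1956,DobrushinO1977,Pippenger1985}, so its rate tends to zero, as the rate of a
repetition code does.

Varshney \cite{Varshney2011} analyzed faulty iterative decoders as a first step toward the limits
of information processing with unreliable circuits, and used the analysis to bound the storage
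capacity of noisy components.  The present paper addresses the corresponding question for
arbitrary processing, which was raised by Elias \cite{Elias1958} and Taylor \cite{Taylor1968b}.
If one computation is to be performed on a long block of inputs, can the probability of error
be driven to zero with a bounded number of noisy gates per logical operation?

It can.  Moreover, the slowdown is bounded, idle bits may be noisy and counted as components,
and the error probability falls exponentially in the blocklength.  The positions of a block need
not belong to separate computations.  They may be the cells of one grid or hypercube computer,
which is then made reliable with constant overhead in hardware and in time.

The obstacle is multiplication.  Algebraic codewords can be multiplied symbol by symbol, but the
product has twice the degree and so lies in a weaker code.  The usual remedy is to decode and
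re-encode, at a cost per bit that grows with the blocklength.  Here the degree is reduced by a
local operation.  Codewords are functions on a surface over $\F_q$, and symbols are their
truncated Taylor expansions along certain lines.  Decimating a Taylor series divides the degree
of the function by $q$, but it also divides the number of known terms by $q$.  The lost terms are
recovered from the geometry: the expansions to order $j$ along half of the lines that cross a
given line determine the expansion to order $2j$ along that line.  A bounded number of
message-passing iterations therefore restores the precision, and corrects errors while doing so.

The results concern existence and order of growth.  The constants are absolute but enormous,
and wires may be long.  For a single computation with arbitrary wiring, the method keeps the
hardware overhead constant but still has a slowdown logarithmic in the width.

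Section~\ref{sec:background} reviews earlier work.  Section~\ref{sec:model} defines computing
capacity and states the coding theorem.  Section~\ref{sec:tools} constructs the codes and the
circuits that act on them.  Section~\ref{sec:block} proves the coding theorem, and
Section~\ref{sec:parallel} treats parallel machines.  Section~\ref{sec:uncoded} removes the
noiseless encoder and decoder and returns to faulty channel decoding.  Section~\ref{sec:conc}
concludes.

\section{Background}
\label{sec:background}

\subsection{Coding and Computing}

Elias \cite{Elias1958} proposed to encode each operand stream separately, to process the
codewords with noisy gates, and to decode the result.  For a one-to-one code and bit-by-bit
processing, he found that the AND operation allows essentially nothing better than repetition.
Negative results of this kind were extended in \cite{PetersonR1959,Winograd1962,Ahlswede1984}.
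Taylor \cite{Taylor1968b} sought a positive computing capacity using low-density parity-check
(LDPC) codes and noisy correcting networks.  As Pippenger pointed out \cite{Pippenger1990}, that
construction is valid only for addition modulo two.

When inputs are not encoded, reading them reliably can require a logarithmic factor
\cite{PippengerST1991,GacsG1994}.  This bound does not apply to the later gates of a long
computation.  Constant redundancy is known for special functions, and for almost all functions,
whose circuits are exponentially large \cite{Pippenger1985}.

\subsection{Related Work}

The closest earlier result on computation is due to Spielman \cite{Spielman1996}.  Using
Reed--Solomon codes and degree reduction in the manner of \cite{BenOrGW1988}, he simulates $T$
steps of a hypercube with $w$ processors, with overhead $\log^{O(1)}w$ in both hardware and time
and with error probability $T2^{-w^{1/4}}$.  Using short blocks lowers the overhead for block
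computation, but it still grows without bound as the error probability tends to zero.  The
framework was extended in \cite{RachlinS2008}.  Anshu et al.\ \cite{AnshuBGNV2026} tolerate an
almost linear number of adversarial faults per step, with overhead $2^{O(\log^{2/3}w)}$.
G\'acs \cite{Gacs1986} achieves reliable computation under the further constraint of local
wiring, again with unbounded overhead.

The closest earlier result on codes is due to Gay and Jeronimo \cite{GayJ2026}, who build on
work of Li, Li, Han, and Liu; see also \cite{DinurLZ2023,KoppartyT2026,GolowichTZ2026}.  They
construct good locally testable codes $C_\ell$ and $C_{2\ell}$ such that products of words of the
first lie in the second, and use them for short probabilistically checkable proofs.  They place
data on a free group orbit and move it by translations and masks, and the same is done here.
Checking a computation needs only one level of multiplication.  Performing it requires a return
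to the original code after every level, and doing this in constant depth is the new step.

Several ingredients are borrowed.  Codes from surfaces, their towers, and modular varieties
appear in \cite{Hansen2001,CouvreurLP2021,Maeda2026}.  Taylor expansions serve as symbols in
multiplicity codes \cite{KoppartySY2014}.  The decimation operator is a relative of the Cartier
operator and of Frobenius splittings \cite{MehtaR1985}, and its contraction of degrees underlies
Christol's theorem \cite{Christol1979}.  The analysis of error reduction follows that of expander
codes \cite{SipserS1996}.

\section{Codes, Circuits, and Capacity}
\label{sec:model}

A \emph{gate} computes any Boolean function of at most two operands; constants and one-step
delays are included.  The \emph{size} of a circuit is its number of gates.  Input pins are
noiseless, and fan-out is unrestricted.  A circuit is \emph{synchronous} if it is arranged in
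layers, each of which reads only the preceding one.  In such a circuit every stored bit passes
through a gate at every step.  Its \emph{width} is the size of its largest layer.

\begin{defin}
In an \emph{$\alpha$-noisy circuit}, each gate is faulty with probability $\alpha$, independently
of the others.  The outputs of faulty gates are arbitrary, and may be chosen by an adversary who
knows the inputs and all fault locations.
\end{defin}

The von Neumann model, in which a faulty gate inverts its output, is a special case.

A \emph{stream} is a vector in $\{0,1\}^k$.  A circuit $\cF$ acts on streams position by
position, which amounts to $k$ evaluations of $\cF$.  Fix an encoder $E_k$ from streams to binary
blocks and a decoder $D_k$ from blocks to streams.  An \emph{implementation} of $\cF$ is a noisy
circuit that receives one encoded block for each input stream and produces one block for each
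output stream.  It errs if any output block decodes to the wrong stream.  Its error probability
is the maximum over all inputs.

\begin{defin}
A rate $R$ is \emph{achievable} at noise level $\alpha$ if there is a sequence of pairs
$(E_k,D_k)$, with blocks of at most $k/R$ bits, such that every circuit $\cF$ has implementations
of size at most $kS/R$ whose error probability tends to zero as $k\to\infty$.  Here $S$ is the size
of $\cF$.  The \emph{computing capacity} $\mathfrak{C}(\alpha)$ is the supremum of the achievable
rates, or zero if there are none.
\end{defin}

The encoder and decoder see one stream at a time and do not depend on $\cF$, so they cannot
do the computation.

\begin{thm}[Coding Theorem for Computation]
\label{thm:main}
There are absolute constants $\alpha_0>0$ and $\theta<\infty$ with the following property.  For
every $k$ there are a systematic encoder $E_k$, with blocks of at most $\theta k$ bits, and a
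decoder $D_k$, such that every circuit of size $S$ and depth $D$ has an implementation of size at
most $\theta kS$ and depth at most $\theta D$ whose error probability is at most
\[
\theta S e^{-k/64}
\]
for all $\alpha\le\alpha_0$.  If the circuit is synchronous, so is the implementation.  In
particular $\mathfrak{C}(\alpha)\ge 1/\theta$ for all $\alpha\le\alpha_0$.
\end{thm}

In the construction, each stream is represented by many codewords, and the one that appears
depends on the history of the computation.  This departure from Elias's one-to-one codes is
necessary for local processing.

\begin{prop}
\label{prop:unique}
Let $E:\{0,1\}^k\to\{0,1\}^N$ have minimum distance $\Delta\ge1$.  Suppose a map sends
$(E(x),E(y))$ to $E(\mathrm{NAND}(x,y))$ for all $x,y$, that each of its output bits depends on at
most $r$ input bits, and that each input bit affects at most $r$ output bits.  Then
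$k/N\le 2(r^2/\Delta)^{1/r}$.
\end{prop}
\begin{IEEEproof}
This uses the sampling argument of Katz and Trevisan \cite{KatzT2000}.  Let $y$ be the $i$th unit
vector.  The output is then one of two fixed codewords, according to the value of $x_i$.  Each
position where these differ gives a set of at most $r$ bits of $E(x)$ that determines $x_i$.  A
greedy choice yields at least $\Delta/r^2$ disjoint such sets.

Put $\zeta=(r^2/\Delta)^{1/r}$, and assume $\zeta\le1$ since otherwise the claim is trivial.  Keep
each position of $E(x)$ independently with probability $\zeta$.  The kept positions determine
$x_i$ with probability at least $1-1/e>1/2$.  They cannot determine more message bits than their
own number, so taking expectations gives $k/2\le\zeta N$.
\end{IEEEproof}

\section{Codes with Local Degree Reduction}
\label{sec:tools}

This section uses basic intersection theory on surfaces \cite{Hartshorne1977}.  If $Z$ is a
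divisor on a smooth surface and $C$ is a smooth projective curve in it, then $Z\cdot C$ is the
degree of $\cO(Z)$ on $C$.  It is zero when $Z$ is principal, and nonnegative when $Z$ is effective
and does not contain $C$.

\subsection{The Surfaces}

Let $\fo=\mathbb{Z}[(1+\sqrt5)/2]$ and let $p=83$, a prime that is inert in $\fo$.  Put
\[
d=p^2+1=6890,\qquad \lambda=2p=166,\qquad \K=\overline{\F}_p .
\]
For $N$ divisible by $4$ and prime to $5p$, call the group
\[
G_N=\ker\big(\SL_2(\fo/N)\to\SL_2(\fo/4)\big)
\]
\emph{admissible}.  The choice $N=2^{a+2}$ gives a group of order $64^a$.  Let $M_N$ be the Hilbert
modular surface over $\K$ that classifies principally polarized abelian surfaces with real
multiplication by $\fo$ and symplectic level-$N$ structure.  Only the following published
properties of these surfaces are used.

\begin{fact}
\label{fact:hilbert}
\begin{enumerate}
\item $M_N$ is a smooth, connected, quasi-projective surface, and $M_N\to M_4$ is a finite
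\'etale Galois cover with group $G_N$ \cite{Rapoport1978}.
\item The supersingular locus of $M_4$ is a nonempty finite union of curves isomorphic to
$\PP^1$.  They cross transversally, two at a time.  Each contains exactly $p^2+1$ crossing points
and has self-intersection $-2p$ \cite{BachmatG1999}; see also \cite{Stamm1997} and the case $g=2$
of \cite{TianX2019}.
\end{enumerate}
\end{fact}

These curves will be called \emph{lines}.  Let $h$ be their number.  To obtain a bounded
alphabet, all of the covers must be defined over one finite field.

\begin{lemma}
\label{lem:descent}
There are a finite field $\F_q\subset\K$ and a quasi-projective model $X_0$ of $M_4$ over $\F_q$ in
which every line is isomorphic to $\PP^1_{\F_q}$, every crossing point is rational, and some
rational point $P$ lies on exactly one line.  For every admissible $G$ there is a finite \'etale
Galois cover $\pi:X\to X_0$ over the same field, with group $G$, such that $X$ is geometrically
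connected and the preimage of each line consists of $|G|$ disjoint copies of that line.
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:descent}.
\end{IEEEproof}

From now on, \emph{bounded} means bounded independently of $G$.  Fix $G$ and $X$.  Denote the
lines of $X$ by $Y_v$, $v\in V$, and call their indices \emph{nodes}.  There are $n=h|G|$ nodes.
Let $A_{uv}=Y_u\cdot Y_v$ for $u\ne v$, and let $A_{vv}=0$.  Since $\pi$ is \'etale and maps each
line isomorphically onto its image,
\begin{equation}
\label{eq:numbers}
Y_v\cdot Y_v=-\lambda,\qquad \sum_u A_{uv}=d .
\end{equation}
Thus $A$ is the adjacency matrix of a $d$-regular multigraph on which $G$ acts.  The points above
$P$ are rational.  Label them $P_g=gP_1$ for $g\in G$.  Each $P_g$ lies on a single line, with
index $v_g$, and the nodes $v_g$ are distinct.

\subsection{Expansion}

For $B\subseteq V$, let $\partial B$ be the set of nodes that have more than $d/4$ edges to $B$.
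It may intersect $B$.

\begin{lemma}
\label{lem:expansion}
If $|B|\le n/16$, then $|\partial B|\le |B|/4$.
\end{lemma}
\begin{IEEEproof}
By resolution of surface singularities \cite{Lipman1978}, $X_\K$ is an open subset of a smooth
connected projective surface.  The Hodge index theorem \cite[V.1.9]{Hartshorne1977} says that the
intersection form of such a surface has exactly one positive eigenvalue.  Hence real divisors
$Y$ and $Z$ with $Y\cdot Y>0$ satisfy
\begin{equation}
\label{eq:hodge}
(Z\cdot Z)(Y\cdot Y)\le (Z\cdot Y)^2 .
\end{equation}
Take $Y=\sum_v Y_v$ and $Z=\sum_v z_vY_v$.  By \eqref{eq:numbers}, $Y\cdot Y=(d-\lambda)n$ and
$Z\cdot Y=(d-\lambda)\sum_v z_v$.  Therefore
\begin{equation}
\label{eq:spectral}
z^TAz\le \lambda\sum_v z_v^2+\frac{d}{n}\Big(\sum_v z_v\Big)^2 .
\end{equation}

Suppose $|\partial B|>|B|/4$, so that both sets are nonempty.  Put $t=|B|/|\partial B|<4$ and
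$z=\mathbf{1}_B+t\mathbf{1}_{\partial B}$.  Then $\sum_v z_v=2|B|$, and $\sum_v z_v^2\le10|B|$
because $0\le z_v\le5$.  Also
\[
z^TAz\ge 2t\,\mathbf{1}_{\partial B}^TA\mathbf{1}_B>d|B|/2 .
\]
Now \eqref{eq:spectral} gives $d/2<10\lambda+d/4$.  This is false, since $d=6890$ and
$40\lambda=6640$.
\end{IEEEproof}

\subsection{Degree Reduction}

The model for the next lemma is the map $\sum c_{ij}x^iy^j\mapsto\sum c_{qi,qj}x^iy^j$ on
$\F_q[x,y]$.  It divides degrees by $q$ and preserves the value at the origin.

\begin{lemma}
\label{lem:rho}
There is an effective divisor $H_0$ on $X_0$, independent of $G$, whose support contains neither
$P$ nor any line and has affine complement.  With $H=\pi^*H_0$, there is an $\F_q$-linear map
$\rho$ from the function field of $X$ to itself such that:
\begin{enumerate}
\item for every function $f$ and every prime divisor $Z$ of $X$,
\begin{equation}
\label{eq:order}
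\ord_Z\rho(f)\ge\left\lfloor \frac{\ord_Z f}{q}\right\rfloor-\mult_Z H ;
\end{equation}
\item if $f$ is regular off $H$, then so is $\rho(f)$, and $\rho(f)(P_g)=f(P_g)$ for all $g\in G$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:rho}.
\end{IEEEproof}

Let $\cL_j$ be the space of functions $f$ with $\dv f+jH\ge0$, together with zero.  The index $j$
plays the role of degree.  Clearly $\cL_i\cL_j\subseteq\cL_{i+j}$, and \eqref{eq:order} gives
\begin{equation}
\label{eq:contract}
\rho(\cL_j)\subseteq\cL_{\lceil j/q\rceil+1}.
\end{equation}
Codewords will come from the space $\cL=\cL_2$.  Write $\ord_v$ for the order of vanishing along
$Y_v$.  It is nonnegative on $\cL$, since $H$ contains no line.

\begin{lemma}
\label{lem:algebra}
\begin{enumerate}
\item Every assignment of values in $\F_q$ to the points $P_g$ is attained by some $f\in\cL$.
\item For $f_1,f_2\in\cL$, the function $f_1\star f_2=1-\rho(f_1f_2)$ lies in $\cL$ and takes the
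value $1-f_1(P_g)f_2(P_g)$ at $P_g$.
\item If also $f_1',f_2'\in\cL$ and $\ord_v(f_i-f_i')\ge qj$ for $i=1,2$, then
$\ord_v(f_1\star f_2-f_1'\star f_2')\ge j$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
The complement of $H$ is affine, because $\pi$ is finite, and its coordinate ring is
$\bigcup_j\cL_j$.  By the Chinese remainder theorem, any assignment is attained in some $\cL_j$.
Since $q\ge83$, one has $\lceil j/q\rceil+1<j$ for every $j\ge3$.  Repeated application of $\rho$
therefore leads into $\cL_2$ without changing the values.  This proves the first claim.

The second claim holds because $1\in\cL_2$ and $\rho(\cL_4)\subseteq\cL_2$.  For the third, the
function
\[
f_1f_2-f_1'f_2'=(f_1-f_1')f_2+f_1'(f_2-f_2')
\]
has order at least $qj$ along $Y_v$.  Apply \eqref{eq:order} with $\mult_{Y_v}H=0$.
\end{IEEEproof}

\subsection{Recovering Precision by Message Passing}

Let $m\ge1$ be a fixed integer with $2H\cdot Y_v\le m$ for all $v$.  It can be chosen independently
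of $G$, since $H\cdot Y_v=H_0\cdot\pi(Y_v)$.  The \emph{symbol of order $j$} of a function
$f\in\cL$ at node $v$ is its class $[f]_v^j$ in
\[
\cM_v^j=\cL\,/\,\{f\in\cL:\ord_vf\ge j\}.
\]
A function in $\cL$ with $\ord_vf\ge i$ is a section of $\cO(2H-iY_v)$.  On $Y_v\cong\PP^1$ this
bundle has degree at most $m+\lambda i$, and the section restricts to zero exactly when
$\ord_vf\ge i+1$.  Hence
\begin{equation}
\label{eq:alphabet}
\dim_{\F_q}\cM_v^j\le\sum_{i=0}^{j-1}(m+\lambda i+1).
\end{equation}
Symbols of bounded order thus have boundedly many bits.

\begin{lemma}
\label{lem:double}
Let $f\in\cL$ and $j\ge m$.  Let $W$ be a set of neighbors of $v$ that accounts for at least $d/2$
of the edges at $v$.  If $\ord_uf\ge j$ for all $u\in W$, then $\ord_vf\ge2j$.
\end{lemma}
\begin{IEEEproof}
Assume $f\ne0$ and put $i=\ord_vf$.  The divisor
\[
Z=\dv f+2H-iY_v-j\sum_{u\in W}Y_u
\]
is effective and does not contain $Y_v$.  So $0\le Z\cdot Y_v\le m+\lambda i-jd/2$.  Since $m\le j$,
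it follows that $\lambda i\ge(d/2-1)j\ge2\lambda j$.
\end{IEEEproof}

This lemma defines a message-passing rule, to be called \emph{lifting}.  Node $v$ receives an
alleged symbol of order $j\ge m$ from each neighbor.  If some $f\in\cL$ agrees with the received
symbols on all but at most $d/4$ edges, the node outputs $[f]_v^{2j}$.  Otherwise it outputs zero.
Any two such functions agree on at least $d/2$ edges, so by Lemma~\ref{lem:double} they give the
same output.  In particular the output is correct whenever at most $d/4$ edges carry wrong
symbols.  Although its definition mentions global functions, for bounded $j$ the rule is a fixed
table with boundedly many input and output bits.

\begin{lemma}
\label{lem:distance}
If $f\in\cL$ is nonzero, then $[f]_v^m\ne0$ for more than $n/16$ nodes.
\end{lemma}
\begin{IEEEproof}
Let $B$ be the set of these nodes.  By Lemma~\ref{lem:double}, $B\subseteq\partial B$.  If
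$|B|\le n/16$, then Lemma~\ref{lem:expansion} forces $B$ to be empty.  Repeated use of
Lemma~\ref{lem:double} then shows that $f$ vanishes to every order along the lines, so $f=0$.
\end{IEEEproof}

\subsection{The Code and Its Organs}

Index the positions of a stream by $G$.  The \emph{class} of $x\in\{0,1\}^G$ is the set of
codewords
\[
\cC(x)=\big\{([f]_v^m)_{v\in V}\;:\;f\in\cL,\ f(P_g)=x_g\text{ for all }g\in G\big\}.
\]
Every class is nonempty by Lemma~\ref{lem:algebra}.  Write all symbols of order $m$ as binary
strings of one bounded length.  The symbol at $v_g$ determines $f(P_g)$, so the strings can be
chosen with first bit equal to $x_g$ at node $v_g$.  The code is then systematic and has constant
rate.

A block \emph{represents $x$ with $e$ errors} if it differs from some word of $\cC(x)$ in at most
$e$ symbols.  By Lemma~\ref{lem:distance}, such a block determines $x$ when $e\le n/32$.

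Three kinds of \emph{instruction} act on streams:
\begin{itemize}
\item the positionwise NAND of two streams;
\item translation by any $t\in G$, which sends $x$ to $(x_{t^{-1}g})_{g\in G}$;
\item production of any fixed stream.
\end{itemize}
Following von Neumann, a circuit that carries out an instruction on blocks is called an
\emph{organ}.

\begin{thm}[Constant-Depth Organs]
\label{thm:organ}
There is an absolute constant $\kappa$ such that, for every admissible $G$, every instruction has
a synchronous organ of size at most $\kappa n$ and depth at most $\kappa$ with the following
property.  Suppose the input blocks represent the operands with $e_1,e_2\le n/32$ errors, where
$e_i=0$ for an absent operand.  Suppose $\phi\le n/64$ gates of the organ are faulty.  Then the
output block represents the result with
\begin{equation}
\label{eq:recursion}
\frac{e_1+e_2}{4}+\phi\;\le\;\frac{n}{32}
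\end{equation}
errors.
\end{thm}
\begin{IEEEproof}
An organ consists of boundedly many stages.  A stage has one \emph{processor} for each node.  A
processor is a synchronous circuit for a table with boundedly many input and output bits, and
processors share no gates.  By padding, give all processors of a stage the same size and depth,
and give all organs the same depth.  The bounds on size and depth are then immediate.

Let $r=\lceil\log_2q\rceil$.  The NAND organ passes each input block through its own branch of $r$
lifting stages.  These raise the order from $m$ to $2^rm\ge qm$.  In a last stage, node $v$ applies
the table
\[
\big([f_1]_v^{2^rm},\,[f_2]_v^{2^rm}\big)\longmapsto[f_1\star f_2]_v^m ,
\]
with output zero on strings that are not symbols.  This table is well defined by
Lemma~\ref{lem:algebra}.  All tables are of bounded size by \eqref{eq:alphabet}.

To count errors, fix $f_1,f_2\in\cL$ whose codewords lie in the classes of the operands and are
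within $e_1$ and $e_2$ symbols of the inputs.  The codeword of $f_1\star f_2$ lies in the class of
the result.  \emph{Mark} symbols by the following rules.
\begin{itemize}
\item Wrong input symbols are marked.
\item The output of a processor that contains a faulty gate is marked.
\item In a lifting stage whose marked inputs form the set $B$, the outputs in $\partial B$ are
marked.
\item In the last stage, the output of a processor with a marked input is marked.
\end{itemize}
By induction, every unmarked symbol is the correct symbol of $f_1$, $f_2$, or $f_1\star f_2$.

By Lemma~\ref{lem:expansion}, a lifting stage with $e\le n/32$ marked inputs and $\phi'\le n/64$
faults has at most $e/4+\phi'\le n/32$ marked outputs.  So branch $i$ ends with at most
$e_i/4+\phi_i$ marks, where $\phi_i$ is the number of faults in that branch.  Adding the marks of the
two branches and the faults of the last stage gives \eqref{eq:recursion}.

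For translation, the map $f\mapsto f\circ t^{-1}$ preserves $\cL$, since $H$ is $G$-invariant.  It
translates the values at the points $P_g$, and it induces bijections $\cM_v^j\to\cM_{tv}^j$.  The
organ has one lifting stage.  In its last stage, node $tv$ reads the symbol at $v$, truncates it to
order $m$, and applies the bijection.  The same count gives at most $e_1/4+\phi$ errors.

Finally, a fixed stream is produced by one stage of processors that output a fixed word of its
class.  This makes at most $\phi$ errors.
\end{IEEEproof}

The output of an organ satisfies the hypothesis on its inputs, so organs can be composed without
limit.  Only the number of faults in each organ matters, and not their location or duration.

\section{Example: Block Computation}
\label{sec:block}

Set $\alpha_0=1/(64e^2\kappa)$, where $e$ now denotes the base of natural logarithms.  Call an organ
\emph{overloaded} if more than $n/64$ of its gates are faulty.  For $\alpha\le\alpha_0$, the Chernoff
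bound gives
\begin{equation}
\label{eq:chernoff}
\Pr[\text{a given organ is overloaded}]\le(64e\kappa\alpha)^{n/64}\le e^{-n/64}.
\end{equation}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Choose an admissible $2$-group with $k\le|G|<64k$, and pad streams with zeros.  Then
$k\le n<64hk$.  The encoder outputs a fixed word of the class of its stream.  The decoder outputs
the stream of a nearest codeword.

Express each gate of the given circuit by a bounded number of instructions, using translation by
the identity as a delay.  Replace each instruction by its organ.  The result has size $O(kS)$ and
depth $O(D)$.  It can be made synchronous if the given circuit is.

If no organ is overloaded, Theorem~\ref{thm:organ} shows by induction that every block represents
the correct stream with $n/32$ errors.  All outputs are then decoded correctly.  A union bound
over the $O(S)$ organs, using \eqref{eq:chernoff}, finishes the proof.
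\end{IEEEproof}

The exponent has the best possible order in $k$.  Indeed, all gates that produce an output block
are faulty together with probability at least $\alpha^{\theta k}$.

\section{Example: A Single Parallel Machine}
\label{sec:parallel}

Translations allow the positions of a stream to interact.  Consider a machine with $w\ge2$ cells
at the vertices of a graph, each holding a fixed number of bits.  At every step, each cell applies
a rule to its own state and the states of its neighbors.  The rules may vary with the cell and
with time.  In a \emph{hypercube machine} the cells are indexed by $\{0,1\}^u$, and at each step all
cells read across one common dimension, specified by the program.

Cells are placed at distinct elements of $G$, so that a configuration becomes a bounded number
of streams.  A simulation receives and returns these streams in coded form.  The code and the
initial and final placements do not depend on the program.

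\begin{thm}
\label{thm:parallel}
For $\alpha\le\alpha_0$, any $T\ge1$ steps of such a machine can be simulated by a synchronous
$\alpha$-noisy circuit of width $O(w)$ and depth $O(T')$, with error probability
$O(T')e^{-w/64}$, where:
\begin{enumerate}
\item $T'=T$ for a rectangular grid of any fixed dimension;
\item $T'=T\log w$ for any graph of bounded degree;
\item $T'=T+\log w$ for a hypercube machine.
\end{enumerate}
The implied constants depend only on the number of bits per cell and on the grid dimension or
degree bound.
\end{thm}
\begin{IEEEproof}
It suffices to find an admissible $G$ with $w\le|G|=O(w)$ and a program of $O(T')$ instructions that
holds $O(1)$ streams at a time.  Idle streams are passed through the identity translation, and the
claim follows from Theorem~\ref{thm:organ} and \eqref{eq:chernoff}.

Two operations take $O(1)$ instructions each.  The first is a \emph{masked move}, which sets
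$y_g\leftarrow x_{t^{-1}g}$ for $g$ in a prescribed subset of $G$ and leaves the rest of $y$
unchanged.  The indicator of the subset is a fixed stream.  The second is the application of
position-dependent rules to $O(1)$ streams.  The truth tables of the rules are fixed streams too.
It remains to deliver to each cell the states of its neighbors.

\emph{Grids.}  Let the side lengths be $w_1,\ldots,w_s$.  Fix distinct primes
$\ell_1,\ldots,\ell_s$ other than $2$, $5$, and $p$.  Let $\Gamma_i=\SL_2(\fo/\ell_i^{a_i})$, with
$a_i\ge0$ least such that $|\Gamma_i|\ge w_i$.  Then $|\Gamma_i|\le\ell_i^6w_i$.  By the Chinese
remainder theorem, $G=\prod_i\Gamma_i$ is admissible.

The group $\SL_2$ over a finite commutative ring is generated by elementary matrices, and $\fo$
has two additive generators.  So $\Gamma_i$ has four generators.  The vertices of a finite connected
graph can be listed so that consecutive ones are at distance at most three \cite{Karaganis1968}.
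Hence $\Gamma_i$ can be listed so that consecutive elements differ by left multiplication by one of
at most $9^3$ elements.  Use these lists as the coordinates of the grid.  All neighbor states are
then delivered by $O(1)$ masked moves.

\emph{Bounded degree.}  Take an admissible $2$-group with $w\le|G|<64w$.  Every permutation of $G$
can be performed by $O(\log w)$ masked moves, by the following form of the Bene\v{s} construction
\cite{Benes1965}.  Choose a chain $G=Q_0>Q_1>\cdots>Q_L=\{1\}$ with all indices equal to two, and
choose $t_j\in Q_j\setminus Q_{j+1}$.  Since $Q_{j+1}$ is normal in $Q_j$, each right coset of $Q_j$ is
a union $C\cup t_jC$ of two right cosets of $Q_{j+1}$.  Pair each $c\in C$ with $t_jc$.  Exchanging the
contents of any set of these pairs takes two masked moves.

Consider a permutation that preserves the right cosets of $Q_j$.  For each item, join its source
pair to its destination pair.  This gives a $2$-regular bipartite multigraph, whose edges have a
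proper $2$-coloring.  One round of exchanges puts the items of the first color in the halves $C$
and the others in the halves $t_jC$.  A permutation preserving the right cosets of $Q_{j+1}$ takes
every item to its destination pair.  One more round of exchanges finishes the job.  By induction,
$2L$ rounds suffice for any permutation of $G$.

The edges of a graph of bounded degree split into $O(1)$ matchings, so each step of the machine
needs $O(1)$ permutations.

\emph{Hypercubes.}  Let $w=2^u$, $a=\lceil u/6\rceil$, and $G=G_N$ with $N=2^{a+2}$.  Then
$w\le|G|=2^{6a}<64w$.  The element
$z=\left(\begin{smallmatrix}1&4\\0&1\end{smallmatrix}\right)$ of $G$ has order $2^a$.

Divide time into phases of $a$ steps.  For each phase, choose $a$ distinct dimensions
$i_0,\ldots,i_{a-1}$ that include all those used in it.  Assign distinct right cosets
$\langle z\rangle g$ to the $2^{u-a}\le2^{5a}$ settings of the other coordinates.  Within its coset,
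place cell $\xi$ at $z^{c}g$, where $c=\sum_j\xi_{i_j}2^j$.  Neighbors across dimension $i_j$ then
differ by left multiplication by $z^{\pm2^j}$, so each step of the phase takes $O(1)$ instructions.
A change of placement is one permutation and takes $O(a)$ instructions.  One change is made before
each phase and one at the end, so the total is $O(T+a)$.
\end{IEEEproof}

The third case removes both polylogarithmic factors from Spielman's theorem, for runs of at least
$\log w$ steps, and raises the error exponent from $w^{1/4}$ to order $w$.  In the first case, if the
rules do not vary with time, the circuit is periodic and may be folded into a loop.  The result is
a fixed machine of $O(w)$ noisy components that runs a cellular automaton with $w$ cells, at
constant slowdown, for $e^{\Omega(w)}$ steps.

\section{Application: Circuits and Decoders with No Reliable Parts}
\label{sec:uncoded}

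The noiseless encoder and decoder can be removed.  What remains is von Neumann's original
setting, where inputs and outputs are plain bits and an output error probability of order $\alpha$
is unavoidable.

\begin{thm}
\label{thm:uncoded}
Let $\cF$ have $\nu$ inputs and $S\ge\max(\nu,2)$ gates, and let $\alpha\le\alpha_0$.  There is a
$k_0=O(\log S)$ such that any $k\ge k_0$ evaluations of $\cF$ can be performed by an $\alpha$-noisy
circuit with uncoded inputs and outputs, using
\[
O(S+\nu\log S)
\]
gates per evaluation.  Each output bit is wrong with probability at most $2\kappa h\alpha+1/S$.
\end{thm}
\begin{IEEEproof}
Let $k_0=|G|$ be the least power of $64$ that is at least $c\ln S$, for a large absolute constant
$c$.  Splitting the evaluations into batches and padding the last one at most doubles the cost, so
assume $k=k_0$.

For each input bit, in position $g$ say, form the stream that has this bit at $g$ and zeros
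elsewhere.  Its block is one of two fixed codewords, so it is produced by one stage of equal-sized
processors that read the input pin.  Treat this stage as an organ with no operand, increasing
$\kappa$ at the outset if necessary.  The OR of $k_0$ such streams is an input stream of $\cF$.  Now
evaluate $\cF$ with NAND and constant organs only.  There are $O(S+\nu k_0)$ organs, each of size
$O(k_0)$.  As the output in position $g$, use the first bit of the symbol at $v_g$.

Let $\mathcal{E}$ be the event that no organ is overloaded.  By \eqref{eq:chernoff}, it fails with
probability at most $1/S$ if $c$ is large enough.  Apply the marking rules from the proof of
Theorem~\ref{thm:organ} to the whole circuit, taking the marks on the inputs of an organ to be those
on the outputs that feed it.  Unmarked symbols are correct.  On $\mathcal{E}$, the number $J$ of marks
on the output of an organ obeys \eqref{eq:recursion}.  An organ has at most $\kappa n\alpha$ faults on
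average, so induction gives
\[
E[J\,\mathbf{1}_{\mathcal{E}}]\le2\kappa n\alpha .
\]

The marks depend only on the locations of the faults.  The marking rules commute with the action
of $G$ on nodes, and both the fault distribution and $\mathcal{E}$ are invariant under this action.
The $k_0$ nodes $v_g$ form one orbit.  So for each of them, the probability that $\mathcal{E}$ holds
and the node is marked is at most $2\kappa n\alpha/k_0=2\kappa h\alpha$.
\end{IEEEproof}

The logarithm is now paid once per input and not once per gate.  A cost of order $\nu\log\nu$ is
known to be necessary for computing the parity of $\nu$ uncoded bits
\cite{PippengerST1991,GacsG1994}.

Let $\cF$ be a channel decoder that reads $\nu$ bits of quantized channel output and has at least
$\nu\log\nu$ gates.  An example is a quantized LDPC decoder run for logarithmically many iterations.
By Theorem~\ref{thm:uncoded}, batches of received words can be decoded on faulty hardware at a
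constant multiple of the fault-free cost, with bit error probability increased by at most
$O(\alpha)+1/S$.  Thus for any target error probability $\eta>2\kappa h\alpha$, the faulty decoder is
asymptotically $\eta$-reliable on every channel where the error probability of the fault-free
decoder tends to zero.  The loss of threshold found in \cite{Varshney2011} for unprotected decoders
can therefore be avoided at constant redundancy.

\section{Conclusions}
\label{sec:conc}

Noisy gates have positive computing capacity.  Constant redundancy and exponentially small error
probability, long known for communication and storage, extend to arbitrary block computation and
to the standard grid and hypercube machines.  The construction rests on two local operations.
Decimation exchanges precision for degree, and message passing on the supersingular lines recovers
the precision.

The value of $\mathfrak{C}(\alpha)$ is not determined here, and the bounds obtained on it and on the
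noise threshold are far too small for practice.  The proofs use only Fact~\ref{fact:hilbert} and the
inequality $d\ge40\lambda$, so simpler surfaces with similar configurations of lines could give
better constants.  It also remains open whether one evaluation of an arbitrarily wired circuit can
be made reliable with constant overhead on encoded inputs.  Theorem~\ref{thm:parallel} shows that,
for wide computations, routing is the only source of unbounded overhead in the present method.

\appendices
\section{Proof of Lemma~\ref{lem:descent}}
\label{app:descent}

Standard facts on \'etale fundamental groups are taken from \cite[Exps.~V, IX, XI]{SGA1}.  Choose a
point $P$ of $M_4$ that lies on exactly one line.  Choose $q$ so that the following finitely many
objects are defined over $\F_q$: the surface with a locally closed projective embedding, the lines
with their isomorphisms to $\PP^1$, the crossing points, and $P$.  Call the resulting surface $X_0$,
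and let $C_0$ be the union of its lines.  Write $C=(C_0)_\K$.

\emph{Every connected cover stays connected over $C$.}  This is a standard use of the Hodge index
theorem; compare \cite{Nori1983}.  Let $M'\to M_4$ be any connected finite \'etale cover.  Since
$\PP^1_\K$ is simply connected, the preimage of each line is a disjoint union of copies of it, and
\eqref{eq:numbers} holds on $M'$.  Each connected component of the preimage of $C$ therefore has
self-intersection equal to $d-\lambda$ times its number of lines, which is positive.  Two different
components would have intersection number zero.  This would contradict \eqref{eq:hodge} on a smooth
compactification of $M'$.  So the preimage of $C$ is connected.  In particular $C$ is connected, and
\begin{equation}
\label{eq:onto}
\pi_1(C,P)\longrightarrow\pi_1(M_4,P)\quad\text{is surjective.}
\end{equation}

\emph{The Galois action is trivial.}  Let $\Sigma=\mathrm{Gal}(\K/\F_q)$.  The rational point $P$ gives
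compatible decompositions
\[
\pi_1(C_0,P)=\pi_1(C,P)\rtimes\Sigma,\qquad \pi_1(X_0,P)=\pi_1(M_4,P)\rtimes\Sigma .
\]
Every finite \'etale cover of $C$ is obtained by gluing trivial covers of the lines, using a
bijection between the fibers at each crossing point.  The same gluing defines a cover of $C_0$ in
which all points above $P$ are rational.  Hence $\Sigma$ acts trivially on that fiber.  It follows
that for $\sigma\in\Sigma$ and $\gamma\in\pi_1(C,P)$, the elements $\sigma\gamma\sigma^{-1}$ and $\gamma$
act identically on the fiber of every finite \'etale cover of $C$.  They are therefore equal.  By
\eqref{eq:onto}, $\Sigma$ also centralizes $\pi_1(M_4,P)$, so
\[
\pi_1(X_0,P)=\pi_1(M_4,P)\times\Sigma .
\]

\emph{Construction of the cover.}  Let $G=G_N$.  The cover $M_N\to M_4$ corresponds to a surjection
$\pi_1(M_4,P)\to G$.  Extend it to $\pi_1(X_0,P)$ by making it trivial on $\Sigma$.  This defines a
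Galois cover $X\to X_0$ with group $G$ such that $X_\K\cong M_N$ and all points above $P$ are rational.

Every finite \'etale cover of $\PP^1_{\F_q}$ is pulled back from $\operatorname{Spec}\F_q$.  It is
therefore trivial as soon as it splits over one rational point.  So $X\to X_0$ is trivial over the
line through $P$, and hence splits over the crossing points of that line.  Since $C$ is connected,
repeating the argument shows that the cover is trivial over every line.

\section{Proof of Lemma~\ref{lem:rho}}
\label{app:rho}

Let $\overline{X}_0$ be the closure of $X_0$ in projective space.  Choose a closed point on each
line, taking $P$ on the line that contains it.  By graded prime avoidance, some homogeneous form of
positive degree vanishes on $\overline{X}_0\setminus X_0$ and at none of the chosen points.  Its
nonvanishing locus in $\overline{X}_0$ is an affine open set $U_0=\operatorname{Spec}R_0$ contained in
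$X_0$.  Its divisor $H_1$ on $X_0$ has support $X_0\setminus U_0$, which contains neither $P$ nor any
line.

Let $\Fr$ denote the $q$-power Frobenius morphism.  The module $\Fr_*R_0$ is $R_0$ with $a\in R_0$
acting as multiplication by $a^q$.  Since $X_0$ is smooth, this module is finitely generated and
projective.  Locally it has the basis $x^iy^j$, $0\le i,j<q$, where $x,y$ are \'etale coordinates.
Let $\mathfrak{m}_P\subset R_0$ be the ideal of $P$.  The map
\[
\Fr_*R_0\longrightarrow R_0/\mathfrak{m}_P=\F_q,\qquad f\longmapsto f(P),
\]
is $R_0$-linear, because $a(P)^q=a(P)$.  By projectivity it lifts to an $R_0$-linear map
$\rho_0:\Fr_*R_0\to R_0$.  Thus $\rho_0(f)(P)=f(P)$.

The map $\rho_0$ is a section over $U_0$ of the coherent sheaf
$\mathcal{H}om(\Fr_*\cO_{X_0},\cO_{X_0})$.  By \cite[II.5.14]{Hartshorne1977}, for some positive
multiple $H_0$ of $H_1$ it extends to an $\cO_{X_0}$-linear map
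\[
\rho_0:\Fr_*\cO_{X_0}\longrightarrow\cO_{X_0}(H_0).
\]
None of these choices involves $G$.

The relative Frobenius of an \'etale morphism is an isomorphism.  In other words, the map
$\pi^*\Fr_*\cO_{X_0}\to\Fr_*\cO_X$ given by $a\otimes f\mapsto a^qf$ is an isomorphism.  Pulling back
$\rho_0$ therefore gives an $\cO_X$-linear map
\[
\rho:\Fr_*\cO_X\longrightarrow\cO_X(H).
\]
At the generic point, this is an additive map of the function field that satisfies
$\rho(a^qf)=a\rho(f)$.  In particular it is $\F_q$-linear.

Let $Z$ be a prime divisor of $X$ with uniformizer $\tau$, and let $f\ne0$.  Write $f=\tau^{qj}f'$ with
$j=\lfloor(\ord_Zf)/q\rfloor$.  Then $f'$ is regular at the generic point of $Z$, so
$\ord_Z\rho(f')\ge-\mult_ZH$.  Since $\rho(f)=\tau^j\rho(f')$, inequality \eqref{eq:order} follows.

Finally, let $R$ be the coordinate ring of $\pi^{-1}(U_0)$, the complement of $H$.  By the
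isomorphism above, every $f\in R$ has the form $\sum_ia_i^qf_i$ with $a_i\in R$ and $f_i\in R_0$.  Then
$\rho(f)=\sum_ia_i\rho_0(f_i)$ lies in $R$.  Each $P_g$ is rational and lies above $P$, so
\[
\rho(f)(P_g)=\sum_ia_i(P_g)f_i(P)=\sum_ia_i(P_g)^qf_i(P)=f(P_g).
\]

\begin{thebibliography}{99}

\bibitem{Shannon1948}
C.~E. Shannon, ``A mathematical theory of communication,'' \emph{Bell Syst. Tech. J.}, vol.~27,
pp. 379--423, 623--656, 1948.

\bibitem{Taylor1968a}
M.~G. Taylor, ``Reliable information storage in memories designed from unreliable components,''
\emph{Bell Syst. Tech. J.}, vol.~47, pp. 2299--2337, 1968.

\bibitem{Kuznetsov1973}
A.~V. Kuznetsov, ``Information storage in a memory assembled from unreliable components,''
\emph{Probl. Peredachi Inf.}, vol.~9, no.~3, pp. 100--114, 1973.

\bibitem{VonNeumann1956}
J.~von Neumann, ``Probabilistic logics and the synthesis of reliable organisms from unreliable
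components,'' in \emph{Automata Studies}. Princeton Univ. Press, 1956, pp. 43--98.

\bibitem{DobrushinO1977}
R.~L. Dobrushin and S.~I. Ortyukov, ``Upper bound on the redundancy of self-correcting arrangements
of unreliable functional elements,'' \emph{Probl. Peredachi Inf.}, vol.~13, no.~3, pp. 56--76, 1977.

\bibitem{Pippenger1985}
N.~Pippenger, ``On networks of noisy gates,'' in \emph{Proc. 26th FOCS}, 1985, pp. 30--38.

\bibitem{Varshney2011}
L.~R. Varshney, ``Performance of LDPC codes under faulty iterative decoding,'' \emph{IEEE Trans.
Inf. Theory}, vol.~57, no.~7, pp. 4427--4444, 2011; arXiv:0806.1215.

\bibitem{Elias1958}
P.~Elias, ``Computation in the presence of noise,'' \emph{IBM J. Res. Develop.}, vol.~2,
pp. 346--353, 1958.

\bibitem{Taylor1968b}
M.~G. Taylor, ``Reliable computation in computing systems designed from unreliable components,''
\emph{Bell Syst. Tech. J.}, vol.~47, pp. 2339--2366, 1968.

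\bibitem{PetersonR1959}
W.~W. Peterson and M.~O. Rabin, ``On codes for checking logical operations,'' \emph{IBM J. Res.
Develop.}, vol.~3, 1959.

\bibitem{Winograd1962}
S.~Winograd, ``Coding for logical operations,'' \emph{IBM J. Res. Develop.}, vol.~6, 1962.

\bibitem{Ahlswede1984}
R.~Ahlswede, ``Improvements of Winograd's result on computation in the presence of noise,''
\emph{IEEE Trans. Inf. Theory}, vol.~30, 1984.

\bibitem{Pippenger1990}
N.~Pippenger, ``Developments in `The synthesis of reliable organisms from unreliable
components','' in \emph{The Legacy of John von Neumann}, Proc. Sympos. Pure Math., vol.~50, 1990,
pp. 311--324.

\bibitem{PippengerST1991}
N.~Pippenger, G.~D. Stamoulis, and J.~N. Tsitsiklis, ``On a lower bound for the redundancy of
reliable networks with noisy gates,'' \emph{IEEE Trans. Inf. Theory}, vol.~37, 1991.

\bibitem{GacsG1994}
P.~G\'acs and A.~G\'al, ``Lower bounds for the complexity of reliable Boolean circuits with noisy
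gates,'' \emph{IEEE Trans. Inf. Theory}, vol.~40, 1994.

\bibitem{Spielman1996}
D.~A. Spielman, ``Highly fault-tolerant parallel computation,'' in \emph{Proc. 37th FOCS}, 1996,
pp. 154--163.

\bibitem{BenOrGW1988}
M.~Ben-Or, S.~Goldwasser, and A.~Wigderson, ``Completeness theorems for non-cryptographic
fault-tolerant distributed computation,'' in \emph{Proc. 20th STOC}, 1988, pp. 1--10.

\bibitem{RachlinS2008}
E.~Rachlin and J.~E. Savage, ``A framework for coded computation,'' in \emph{Proc. IEEE ISIT}, 2008.

\bibitem{AnshuBGNV2026}
A.~Anshu, N.~P. Breuckmann, L.~Golowich, Q.~T. Nguyen, and U.~Vazirani, ``Classical adversarial
fault-tolerance and PCPs,'' arXiv:2608.16860, 2026.

\bibitem{Gacs1986}
P.~G\'acs, ``Reliable computation with cellular automata,'' \emph{J. Comput. Syst. Sci.}, vol.~32,
pp. 15--78, 1986.

\bibitem{GayJ2026}
W.~Gay and F.~G. Jeronimo, ``Constant-query PCPs of length $O(n\log n)$ for Circuit-SAT via
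code-to-PCP holography,'' arXiv:2611.37771, 2026.

\bibitem{DinurLZ2023}
I.~Dinur, S.~Liu, and R.~Y. Zhang, ``New codes on high dimensional expanders,'' preprint, 2023.

\bibitem{KoppartyT2026}
S.~Kopparty and I.~Tamo, ``Algebraic expander codes,'' arXiv:2603.24788, 2026.

\bibitem{GolowichTZ2026}
L.~Golowich, I.~Tamo, and G.~Zhu, ``Improved transversal non-Clifford gates from cup products,''
arXiv:2609.27801, 2026.

\bibitem{Hansen2001}
S.~H. Hansen, ``Error-correcting codes from higher-dimensional varieties,'' \emph{Finite Fields
Appl.}, vol.~7, 2001.

\bibitem{CouvreurLP2021}
A.~Couvreur, P.~Lebacque, and M.~Perret, ``Toward good families of codes from towers of surfaces,''
\emph{Contemp. Math.}, vol. 770, 2021.

\bibitem{Maeda2026}
Y.~Maeda, ``Asymptotically good codes from Siegel modular varieties,'' arXiv:2611.14125, 2026.

\bibitem{KoppartySY2014}
S.~Kopparty, S.~Saraf, and S.~Yekhanin, ``High-rate codes with sublinear-time decoding,''
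\emph{J. ACM}, vol.~61, no.~5, 2014.

\bibitem{MehtaR1985}
V.~B. Mehta and A.~Ramanathan, ``Frobenius splitting and cohomology vanishing for Schubert
varieties,'' \emph{Ann. of Math.}, vol. 122, pp. 27--40, 1985.

\bibitem{Christol1979}
G.~Christol, ``Ensembles presque p\'eriodiques $k$-reconnaissables,'' \emph{Theoret. Comput. Sci.},
vol.~9, pp. 141--145, 1979.

\bibitem{SipserS1996}
M.~Sipser and D.~A. Spielman, ``Expander codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~42,
pp. 1710--1722, 1996.

\bibitem{KatzT2000}
J.~Katz and L.~Trevisan, ``On the efficiency of local decoding procedures for error-correcting
codes,'' in \emph{Proc. 32nd STOC}, 2000, pp. 80--86.

\bibitem{Hartshorne1977}
R.~Hartshorne, \emph{Algebraic Geometry}. Springer, 1977.

\bibitem{Rapoport1978}
M.~Rapoport, ``Compactifications de l'espace de modules de Hilbert--Blumenthal,''
\emph{Compositio Math.}, vol.~36, pp. 255--335, 1978.

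\bibitem{BachmatG1999}
E.~Bachmat and E.~Z. Goren, ``On the non ordinary locus in Hilbert--Blumenthal surfaces,''
\emph{Math. Ann.}, vol. 313, pp. 475--506, 1999.

\bibitem{Stamm1997}
H.~Stamm, ``On the reduction of the Hilbert--Blumenthal-moduli scheme with $\Gamma_0(p)$-level
structure,'' \emph{Forum Math.}, vol.~9, pp. 405--455, 1997.

\bibitem{TianX2019}
Y.~Tian and L.~Xiao, ``Tate cycles on some quaternionic Shimura varieties mod $p$,''
\emph{Duke Math. J.}, vol. 168, 2019; arXiv:1410.2321.

\bibitem{Lipman1978}
J.~Lipman, ``Desingularization of two-dimensional schemes,'' \emph{Ann. of Math.}, vol. 107,
pp. 151--207, 1978.

\bibitem{Karaganis1968}
J.~J. Karaganis, ``On the cube of a graph,'' \emph{Canad. Math. Bull.}, vol.~11, pp. 295--296, 1968.

\bibitem{Benes1965}
V.~E. Bene\v{s}, \emph{Mathematical Theory of Connecting Networks and Telephone Traffic}.
Academic Press, 1965.

\bibitem{SGA1}
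A.~Grothendieck, \emph{Rev\^etements \'Etales et Groupe Fondamental (SGA 1)}, Lecture Notes in
Math., vol. 224. Springer, 1971.

\bibitem{Nori1983}
M.~V. Nori, ``Zariski's conjecture and related problems,'' \emph{Ann. Sci. \'Ecole Norm. Sup.},
vol.~16, pp. 305--344, 1983.

\end{thebibliography}

\end{document}
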